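\documentclass[10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
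\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}

\title{\textbf{\large THE REGULATOR OF A NUMBER FIELD AT VARYING PRIMES}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the $p$-adic regulator map of a fixed number field uniformly in $p$. For every number field, at least one third of the elementary divisors of this map have valuation less than $k$, outside a set of primes of upper density $O(k^{-c})$. We deduce this from a version modulo $p^k$, uniform in $p$, of the Waldschmidt--Roy theorem on the rank of matrices of linear forms in logarithms. The proof uses an interpolation matrix over a number field which does not depend on $p$, and which Frobenius forces to degenerate at every exceptional prime of a dyadic interval.
\end{abstract}

\tableofcontents

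\section{Introduction}

Let $K$ be a number field, with discriminant $\Delta_K$ and unit rank $r$. For a prime $p\nmid 2\Delta_K$, the $p$-adic regulator of $K$ is, in Kato's normalisation \cite{Kat91}, the syntomic first Chern class
\[
c_1^{\mathrm{syn}}:\cO_K^\times\otimes\Z_p\longrightarrow\cO_K\otimes\Z_p,\qquad u\longmapsto\frac1p\log\Big(\frac{u^p}{\varphi(u)}\Big),
\]
where $\varphi$ is the lift of Frobenius. Leopoldt's conjecture asserts that this map is injective. Bouis and Gazda \cite{BG26} constructed a cyclosyntomic class, of which these maps are the $p$-adic realisations, in order to treat all primes within one theory. Behind this construction lies an arithmetic question: for a fixed field $K$, what can be proved about these maps that is uniform in $p$?

\begin{definition}[Regulator exponents]
The \emph{regulator exponents} of $K$ at $p\nmid2\Delta_K$ are the valuations
\[
0\le a_1(p)\le\dots\le a_r(p)\le\infty
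\]
of the elementary divisors of $c_1^{\mathrm{syn}}$, viewed as a map of free $\Z_p$-modules.
\end{definition}

The classical problem is the finiteness of these exponents. Brumer \cite{Bru67} proved that they are all finite if $K$ is abelian over $\Q$ or over an imaginary quadratic field. Waldschmidt \cite{Wal81} proved that at least half of them are finite for every $K$, and this was refined by Laurent \cite{Lau89} and Roy \cite{Roy92}. A proof of the $p$-adic Schanuel conjecture, which implies Leopoldt's conjecture, was announced by OpenAI in December 2026 (see \cite{VPR26} for a report); we do not use it.

Finiteness at each prime gives no control on the exponents as $p$ varies. Gras \cite{Gra16} conjectured that $a_r(p)=0$ for all large $p$. B\"ockle--Guiraud--Kalyanswamy--Khare \cite{BGKK18} call the version of this statement for almost all $p$ the mod $p$ Leopoldt conjecture, and Maire--Rougnant \cite{MR19} obtained results for particular fields under the $abc$ conjecture. Unconditional progress is very recent, and the results we know concern one logarithm at a time. Adapting a determinant method of Matsusaka, Bachmann \cite{Bac26} proved that there are infinitely many non-Wieferich primes to base $2$, and these were then shown to have positive lower density \cite{NW26}. The valuations of the Fermat quotients of a fixed rational number are bounded on average over dyadic intervals in \cite[Theorem~1.4]{LPF26}, which is the closest earlier work to ours.

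In this article, we prove a uniform bound for arbitrary number fields.

\begin{definition}[Tight functions]\label{def:tight}
A function $f$ with values in $[0,\infty]$, defined on all but finitely many primes, is \emph{tight} if there exist $c,C>0$ such that
\[
\#\{p\le x: f(p)\ge k\}\le C\,\frac{\pi(x)}{\min(k,x)^{c}}\qquad\text{for all }x\ge2,\ k\ge1.
\]
\end{definition}

Thus a tight function is less than $k$ outside a set of primes of upper density $O(k^{-c})$, and, on a set of density one, it is smaller than any given function tending to infinity. A sum of tight functions is tight.

\begin{theoremintro}[See Corollary~\ref{cor:third}]\label{thmA}
For every number field $K$ of unit rank $r\ge1$, the function $p\mapsto a_{\lceil r/3\rceil}(p)$ is tight.
\end{theoremintro}

The difficulty in higher rank is that a degeneracy of the regulator modulo $p^k$ is a linear relation with coefficients in $\Z_p$, and these coefficients change with $p$. There is no fixed linear form in logarithms to be bounded. We deduce Theorem~\ref{thmA} from a statement about matrices with entries in the space $\cL:=\Qb\otimes_\Z\Qb^\times$ of formal linear forms in logarithms. Given such a matrix $M$, let $m_\rho(M,p)$ be the least valuation of a minor of size $\rho$ of its syntomic realisation, at the worst place above $p$ (Definition~\ref{def:minors}).

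\begin{theoremintro}[Uniform rank theorem; see Theorem~\ref{thm:matrix} and Corollary~\ref{cor:structural}]\label{thmB}
Let $M$ be an $n\times e$ matrix with entries in $\cL$.
\begin{enumerate}
\item If $M$ has structural rank $r\ge1$, then $m_{\lceil r/3\rceil}(M,-)$ is tight.
\item If the entries of $M$ are linearly independent over $\Qb$, then $m_\rho(M,-)$ is tight for $\rho=\lceil ne/(e+2n)\rceil$.
\end{enumerate}
\end{theoremintro}

For a single logarithm of a rational number, this is a statement of the type considered in \cite{LPF26}, and we claim no novelty in that case. Part (2) improves Theorem~\ref{thmA} when the Galois group is known.

\begin{theoremintro}[See Theorem~\ref{thm:galois}]\label{thmC}
Let $K$ be a number field of positive unit rank, with Galois closure $\widetilde K$. Let $G=\Gal(\widetilde K/\Q)$ and $H=\Gal(\widetilde K/K)$. For an irreducible representation $V$ of $G$, let $d_V$ be its dimension and $d_V^+$ be the dimension of the subspace fixed by a complex conjugation. Then $a_{r^\flat}$ is tight, where
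\[
r^\flat:=\sum_{V\ne1}\dim V^H\cdot\Big\lceil\frac{d_Vd_V^+}{d_V+2d_V^+}\Big\rceil.
\]
In particular, all the regulator exponents are tight if $d_V^+\le1$ whenever $V^H\neq0$.
\end{theoremintro}

The last condition holds for the fields in Brumer's theorem.

The proof uses an interpolation determinant in the sense of Laurent \cite{Lau91}. Applied at one large prime $p$, this method loses a power of $p$, because algebraic numbers have to be raised to a power of size about $p$ before the logarithm converges on them. We instead construct one algebraic integer which is highly divisible by all the exceptional primes in an interval $(\lambda,2\lambda]$. The principle of collecting Frobenius congruences at many primes goes back at least to Dobrowolski \cite{Dob79}, and many primes are also made to divide one determinant in \cite{Bac26,NW26}.

Our auxiliary polynomials involve \emph{two} copies $Y$ and $W$ of the multiplicative variables, together with logarithmic variables $Z$. We evaluate them at
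\[
Y=\alpha(1+z),\qquad W=\sigma(\alpha),\qquad Z=\log(1+z),
\]
where $\sigma$ is a Galois automorphism. Nothing here depends on $p$, but for every prime with Frobenius $\sigma$ we have
\[
Y^p=W\exp\big(p\,(Z+c_1^{\mathrm{syn}}(\alpha))\big).
\]
This identity converts a degeneracy of the regulator into a degeneracy of the interpolation matrix (Proposition~\ref{prop:frob}). Non-vanishing comes from Philippon's zero estimate \cite{Phi86}. The resulting Theorem~\ref{thm:subgroup} is modelled on Waldschmidt's linear subgroup theorem \cite{Wal00}, and the passage to algebraic coefficients follows an idea of Roy \cite{Roy92}.

These results fall short of the mod $p$ Leopoldt conjecture in two ways. First, they bound the exponents but do not show that they vanish, since $k$ has to be large in terms of the heights of the units. Second, for a general field they reach one third of the rank. The source of this constant is explained in Remark~\ref{rem:third}.

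\subsection*{Notation.}
We regard $\Qb$ as a subfield of $\C$. Valuations above $p$ are normalised by $v_p(p)=1$. We use multi-index notation, with $|\tau|=\sum\tau_i$ and $\tau!=\prod\tau_i!$. Implied constants may depend on the fixed data (fields, algebraic numbers, dimensions), but never on $p$, $k$, $\lambda$ or $x$.

\section{The syntomic logarithm}

In this section, we recall the syntomic logarithm and define the invariants of a matrix that appear in Theorem~\ref{thmB}.

\subsection{Review of the syntomic logarithm}

Let $p$ be an odd prime, and let $A$ be a finite \'etale $\Z_p$-algebra or the ring $W(\overline{\mathbb F}_p)\subseteq\C_p$. Then $A$ has a unique lift of Frobenius $\varphi$, and these lifts commute with all morphisms of $\Z_p$-algebras between such rings.

\begin{definition}[Syntomic logarithm]
The \emph{syntomic logarithm} is the group homomorphism
\[
\delta:A^\times\longrightarrow A,\qquad\delta(a):=\frac1p\log\Big(\frac{a^p}{\varphi(a)}\Big)=(p-\varphi)\Big(\frac{\log_pa}{p}\Big).
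\]
\end{definition}

For $A=\cO_K\otimes\Z_p$, it induces the map $c_1^{\mathrm{syn}}$. Since $p$ is odd, we have
\begin{equation}\label{eq:delta}
a^p=\varphi(a)\exp(p\,\delta(a)).
\end{equation}

\begin{remark}\label{rem:log}
The operator $p-\varphi$ is a $\Z_p$-linear automorphism of $A$. The regulator exponents are therefore also those of the map $p^{-1}\log_p$.
\end{remark}

\subsection{Matrices of formal logarithms}

An element $\ell=\sum\beta_i\otimes\gamma_i$ of $\cL$ has, for all but finitely many $p$ and every embedding $\iota:\Qb\to\C_p$, a \emph{syntomic realisation}
\[
\delta_\iota(\ell):=\sum\iota(\beta_i)\,\delta(\iota\gamma_i)\in W(\overline{\mathbb F}_p).
\]

\begin{definition}\label{def:minors}
For a matrix $M$ with entries in $\cL$, and all but finitely many $p$, we set
\[
m_\rho(M,p):=\max_{\iota:\Qb\to\C_p}\ \min\{v_p(\Delta):\Delta\text{ is a minor of size }\rho\text{ of }\delta_\iota(M)\}.
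\]
\end{definition}

\begin{remark}\label{rem:minors}
The function $m_\rho(M,-)$ is unchanged by transposition, and it is bounded above by the corresponding function of any submatrix with at least $\rho$ rows and columns. By the Cauchy--Binet formula, multiplying $M$ by invertible matrices over $\Qb$ changes it at finitely many primes only. If $M$ is block diagonal with blocks $M_i$, then $m_{\sum\rho_i}(M,p)\le\sum m_{\rho_i}(M_i,p)$.
\end{remark}

\begin{definition}[Structural rank and semistability]
Let $M$ be an $n\times e$ matrix with entries in $\cL$. Its \emph{structural rank} is its rank over the fraction field $F$ of $\mathrm{Sym}_{\Qb}\cL$. Write $M=\sum_jM_j\ell_j$, where the $\ell_j\in\cL$ are linearly independent and the $M_j$ are matrices over $\Qb$. For a subspace $V\subseteq\Qb^e$, the subspace $M(V):=\sum_jM_jV$ of $\Qb^n$ does not depend on this choice. We call $M$ \emph{semistable} if
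\[
\dim M(V)\ge\frac ne\dim V\qquad\text{for every subspace }V\subseteq\Qb^e.
\]
\end{definition}

\begin{lemma}\label{lem:semistable}
A square matrix of full structural rank is semistable. A matrix whose entries are linearly independent over $\Qb$ is semistable.
\end{lemma}

\begin{proof}
In the first case, $M$ maps $V\otimes F$ injectively to $M(V)\otimes F$. In the second case, we can take the $M_j$ to be the elementary matrices, so that $M(V)=\Qb^n$ for every $V\ne0$.
\end{proof}

\section{The Frobenius interpolation matrix}

In this section, we prove a linear subgroup theorem modulo $p^k$ which is uniform in $p$ (Theorem~\ref{thm:subgroup}). We fix a Galois number field $E$, integers $n,l\ge1$ and $b,\rho\ge0$, and group homomorphisms
\[
\alpha=(\alpha_1,\dots,\alpha_n):\Z^l\longrightarrow(E^\times)^n,\qquad X=(X_1,\dots,X_b):\Z^l\longrightarrow\cO_E^b.
\]
We only consider odd primes $p$ which are unramified in $E$ and above which all the $\alpha_i(s)$ are units. For $\fp\mid p$, we write $\cO_\fp$ for the completion of $\cO_E$ and $\delta_\fp$ for its syntomic logarithm.

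\subsection{Construction of the matrix}

In this subsection, we state the local and global hypotheses, and define the matrix.

\begin{definition}[Degenerate primes]
Let $k\ge1$ be an integer. A prime $\fp$ is \emph{$k$-degenerate} if there exist homomorphisms $\xi_1,\dots,\xi_\rho:\Z^l\to\cO_\fp$ such that each of the homomorphisms $\delta_\fp\circ\alpha_i$ is congruent modulo $p^k$ to an $\cO_\fp$-linear combination of $X_1,\dots,X_b,\xi_1,\dots,\xi_\rho$.
\end{definition}

The $\xi_j$ are allowed to depend on $\fp$.

\begin{definition}[Admissible data]\label{def:admissible}
For a subgroup $\Lambda\subseteq\Z^l$, let $c_m(\Lambda)$ be the rank of the group $\{t\in\Z^n:\alpha(s)^t=1\text{ for all }s\in\Lambda\}$, and let $c_a(\Lambda)$ be the codimension in $E^b$ of the $E$-span of $X(\Lambda)$. The triple $(\alpha,X,\rho)$ is \emph{admissible} if $c_m(\Lambda)=c_a(\Lambda)=0$ whenever $\rk\Lambda=l$, and
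\begin{equation}\label{eq:admissible}
\Big(1-\frac\rho n\Big)(l-\rk\Lambda)>\frac{2\rho}{n}\,c_m(\Lambda)+c_a(\Lambda)\qquad\text{whenever }\rk\Lambda<l.
\end{equation}
\end{definition}

We assume for the rest of this section that $(\alpha,X,\rho)$ is admissible. Taking $\Lambda=0$ shows that $\rho<n$.

\begin{notation}\label{not:parameters}
We fix the constants
\[
\nu:=3n+b,\qquad\eta:=\frac1{2n(n+l)},\qquad\kappa:=2^{2n+\rho+1}3^{n+b}.
\]
Let $k$ be an integer which is sufficiently large in terms of the fixed data, and let $\lambda\ge k^\nu$ be an integer. We set
\[
d:=\big\lceil(\kappa k^\rho)^{1/n}\big\rceil,\qquad S:=\big\lceil k^{1-\rho/n-\eta}\big\rceil,\qquad T:=\lambda\big\lceil k^{1-\eta}\big\rceil,\qquad L:=\lambda^nd^{2n}k^{n+b}.
\]
Note that $1-\rho/n-\eta>0$, so that $dS\ll k^{1-\eta}$.
\end{notation}

\begin{construction}[Frobenius interpolation matrix]\label{con:matrix}
Let $\sigma\in\Gal(E/\Q)$. Let $Y$, $W$ and $Z$ be $n$-tuples of variables, and $U$ be a $b$-tuple of variables. For a polynomial $P(Y,W,Z,U)$ over $E$ and $s\in\Z^l$, we set
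\[
\ev_s(P):=P\big(\alpha(s)(1+z),\ \sigma\alpha(s),\ \log(1+z),\ X(s)\big)\in E[\![z_1,\dots,z_n]\!],
\]
where products and logarithms are taken coordinatewise. The matrix $A_\sigma$ has its columns indexed by the $L$ monomials
\begin{equation}\label{eq:monomials}
P=Y^hW^tZ^jU^m,\qquad0\le h_i<d\lambda,\quad0\le t_i<d,\quad0\le j_i<k,\quad0\le m_i<k.
\end{equation}
Its rows are indexed by the pairs $(s,\tau)$ with $s\in\{0,\dots,\nu S\}^l$, $\tau\in\Z_{\ge0}^n$ and $|\tau|\le\nu T$. Its entry at $((s,\tau),P)$ is the coefficient of $z^\tau$ in $\ev_s(P)$.
\end{construction}

\subsection{Divisibility and size}

In this subsection, we estimate the minors of $A_\sigma$.

\begin{proposition}[Frobenius divisibility]\label{prop:frob}
Let $\fp$ be a $k$-degenerate prime with Frobenius element $\sigma$, above a prime $p\in(\lambda,2\lambda]$. Then every minor of size $L$ of $A_\sigma$ has $\fp$-adic valuation at least $kL/4$.
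\end{proposition}

\begin{proof}
Let $\mathcal D$ be the $\cO_\fp$-span of the divided powers $z^\tau/\tau!$ in $E_\fp[z]/(z)^{\nu T+1}$. It is a subring, finite and free over $\cO_\fp$, and it contains each $\log(1+z_i)$. Let $\mathcal R$ be the product of copies of $\mathcal D$ indexed by $s\in\{0,\dots,\nu S\}^l$. Through the maps $\ev_s$, we view $Y_i,W_i,Z_i,U_i$ as elements of $\mathcal R$. We also view the functions $\xi_j$ and $\theta_i:=\delta_\fp\circ\alpha_i$ of $s$ as elements of $\mathcal R$.

The automorphism $\sigma$ induces $\varphi$ on $\cO_\fp$, and $(1+z_i)^p=\exp(p\log(1+z_i))$. So \eqref{eq:delta} gives
\[
Y_i^p=W_i\exp\big(p(Z_i+\theta_i)\big)\qquad\text{in }\mathcal R.
\]
Given a monomial \eqref{eq:monomials}, write $h=h'+ph''$ with $0\le h'_i<p$. Then $0\le h_i''<d$, because $p>\lambda$, and
\[
Y^hW^tZ^jU^m=Y^{h'}W^{t+h''}Z^jU^m\exp\Big(p\sum_ih_i''(Z_i+\theta_i)\Big).
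\]
For every $a\ge0$ we have $v_p(p^a/a!)\ge a/2$. Modulo $p^k\mathcal R$, the exponential is thus a polynomial of degree less than $2k$ in the elements $Z_i+\theta_i$, with coefficients in $\Z_p$. By degeneracy, each $\theta_i$ is congruent to an $\cO_\fp$-linear combination of the coordinates of $U$ and $\xi$. Every monomial \eqref{eq:monomials} is therefore congruent modulo $p^k\mathcal R$ to an $\cO_\fp$-linear combination of the elements
\[
Y^{h'}W^{t'}Z^{j'}U^{m'}\xi^{u},\qquad h'_i<p,\quad t'_i<2d,\quad j'_i<3k,\quad m'_i<3k,\quad u_i<2k.
\]
The number of these elements is at most
\[
(2\lambda)^n(2d)^n(3k)^{n+b}(2k)^\rho=\tfrac12\,\kappa k^\rho\cdot\lambda^nd^nk^{n+b}\le L/2.
\]

Take a square submatrix of $A_\sigma$ of size $L$, and multiply each of its rows $(s,\tau)$ by $\tau!$. The entries of the new matrix are coordinates in the divided power basis of $\mathcal R$. It is thus of the form $B+p^kB'$, where $B$ and $B'$ have entries in $\cO_\fp$ and $B$ has rank at most $L/2$. Expanding by columns, its determinant has valuation at least $kL/2$. Finally,
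\[
v_p(\tau!)\le\frac{\nu T}{p-1}\le\nu\lceil k^{1-\eta}\rceil\le\frac k4
\]
for $k$ large, so removing the factorials lowers the valuation by at most $kL/4$.
\end{proof}

\begin{proposition}[Size]\label{prop:size}
There exists an integer $N\ge1$ such that all the entries of $NA_\sigma$ lie in $\cO_E$, and all their conjugates have absolute value at most $\exp(O(\lambda k^{1-\eta}\log k))$.
\end{proposition}

\begin{proof}
An entry of $A_\sigma$ is the product of the three factors
\[
\alpha(s)^h\,\sigma\alpha(s)^t,\qquad X(s)^m,\qquad\text{and the coefficient of }z^\tau\text{ in }\prod_i(1+z_i)^{h_i}\log(1+z_i)^{j_i}.
\]
The first is a product of at most $R:=l\nu S\cdot nd(\lambda+1)\ll\lambda k^{1-\eta}$ elements of a fixed finite subset of $E$. Let $N_0$ be a common denominator of this subset. The second factor is an algebraic integer whose conjugates are at most $\exp(O(k\log k))$. The third is a rational number. By Cauchy's inequality on $|z_i|=1/2$, where $|\log(1+z_i)|<1$, its absolute value is at most $(3/2)^{nd\lambda}2^{\nu T}$.

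It remains to bound the denominator of the third factor. For $j<k$ and $a\le\nu T$, the coefficient of $z_1^a$ in $\log(1+z_1)^j$ is a sum of terms $\pm1/(a_1\cdots a_j)$, where the $a_i$ are positive integers with sum $a$. If they are arranged in decreasing order, then $a_i\le\nu T/i$. So $a_1\cdots a_j$ divides
\[
\Omega:=\prod_{i=1}^k\operatorname{lcm}\big(1,\dots,\lfloor\nu T/i\rfloor\big),
\]
and $\log\Omega\ll T\log k$ by Chebyshev's bound. We take $N:=N_0^R\,\Omega^n$.
\end{proof}

\subsection{The zero estimate}

In this subsection, we prove that $A_\sigma$ has rank $L$. We use the following form of Philippon's zero estimate \cite[Th\'eor\`eme~2.1]{Phi86}; see also \cite[Chapters~5 and~8]{Wal00}. It is obtained by keeping one monomial of the multidegree form of the obstructing subgroup.

\begin{theorem}[Philippon]\label{thm:philippon}
Let $\mathbf G=\G_a^{n_0}\times\G_m^{n_1}$ over $\C$, of dimension $\nu$. Let $\mathcal W\subseteq\Lie\mathbf G$ be a subspace, $\Sigma\subseteq\mathbf G(\C)$ be a finite set containing the identity, and $T,D_0,\dots,D_{n_1}$ be positive integers. Let $P\ne0$ be a polynomial of total degree at most $D_0$ in the additive variables, and of degree at most $D_i$ in the $i^{th}$ multiplicative variable. Assume that $P$ vanishes to order greater than $\nu T$ along $\mathcal W$ at every sum of $\nu$ elements of $\Sigma$.

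Then there exists a connected algebraic subgroup $\mathbf H=\mathbf H_a\times\mathbf H_m\ne\mathbf G$, where $\mathbf H_a\subseteq\G_a^{n_0}$ and $\mathbf H_m\subseteq\G_m^{n_1}$, such that
\[
T^{\dim\mathcal W-\dim(\mathcal W\cap\Lie\mathbf H)}\cdot\#\big((\Sigma+\mathbf H)/\mathbf H\big)\le C_\nu\,D_0^{\codim\mathbf H_a}\prod_{i\in\{1,\dots,n_1\}\setminus I}D_i
\]
for every set $I$ of multiplicative coordinates which form a transcendence basis of $\C(\mathbf H_m)$. The constant $C_\nu$ depends only on $\nu$.
\end{theorem}

\begin{proposition}\label{prop:rank}
The matrix $A_\sigma$ has rank $L$.
\end{proposition}

\begin{proof}
Suppose that a nonzero linear combination $P$ of the monomials \eqref{eq:monomials} lies in the kernel of $A_\sigma$. Consider the group $\mathbf G=\G_a^n\times\G_a^b\times\G_m^n\times\G_m^n$ with coordinates $(Z,U,Y,W)$, and set
\[
\gamma(s):=\big(0,X(s),\alpha(s),\sigma\alpha(s)\big),\qquad\mathcal W:=\{(w,0,w,0):w\in\C^n\}.
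\]
The map $\gamma:\Z^l\to\mathbf G(\C)$ is a homomorphism. Substituting $z_i=e^{w_i}-1$ shows that $P$ vanishes to order greater than $\nu T$ along $\mathcal W$ at $\gamma(s)$, for every $s\in\{0,\dots,\nu S\}^l$. We apply Theorem~\ref{thm:philippon} with $\Sigma=\gamma(\{0,\dots,S\}^l)$, and obtain a subgroup $\mathbf H$.

Let $\Lambda:=\gamma^{-1}(\mathbf H)$. There are $l-\rk\Lambda$ standard basis vectors of $\Z^l$ which are independent modulo $\Lambda$, so $\#((\Sigma+\mathbf H)/\mathbf H)\ge S^{l-\rk\Lambda}$. Let $\mathbf H_Y\subseteq\G_m^n$ be the projection of $\mathbf H_m$ to the coordinates $Y$. Let $c_Y$ be its codimension, and let $c_W:=\codim\mathbf H_m-c_Y$. We choose for $I$ a set of $n-c_Y$ coordinates of $Y$, completed by $n-c_W$ coordinates of $W$. Finally, let $c$ be the codimension in $\C^n$ of
\[
\mathcal W_0:=\{w\in\C^n:(w,0)\in\mathbf H_a\text{ and }(w,0)\in\Lie\mathbf H_m\}.
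\]
The zero estimate then reads
\begin{equation}\label{eq:zero}
T^c\,S^{l-\rk\Lambda}\ll k^{\codim\mathbf H_a}(d\lambda)^{c_Y}d^{c_W}.
\end{equation}

We first compare the powers of $\lambda$. Since $\mathcal W_0\subseteq\Lie\mathbf H_Y$, we have $c\ge c_Y$. If $c>c_Y$, then \eqref{eq:zero} and $T\ge\lambda$ give
\[
\lambda\ll k^{n+b}d^{2n}\ll k^{n+b+2\rho}\le k^{\nu-2},
\]
which contradicts $\lambda\ge k^\nu$ for $k$ large. Hence $c=c_Y$ and $\mathcal W_0=\Lie\mathbf H_Y$.

It follows that $\mathbf H_m$ contains $\mathbf H_Y\times1$, so $\mathbf H_m=\mathbf H_Y\times\mathbf H_W$ for a subtorus $\mathbf H_W\subseteq\G_m^n$ of codimension $c_W$. Let $c_U$ be the codimension in $\C^b$ of $\mathbf H_U:=\{u:(0,u)\in\mathbf H_a\}$. As $\mathbf H_a$ contains $\mathcal W_0\times\mathbf H_U$, we have $\codim\mathbf H_a\le c_Y+c_U$. Since $T\ge\lambda k^{1-\eta}$, the estimate \eqref{eq:zero} gives
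\begin{equation}\label{eq:zero2}
S^{l-\rk\Lambda}\ll k^{n\eta}\,d^{c_Y+c_W}\,k^{c_U}.
\end{equation}

For $s\in\Lambda$, we have $\alpha(s)\in\mathbf H_Y$, $\sigma\alpha(s)\in\mathbf H_W$ and $X(s)\in\mathbf H_U$. The tuples $\alpha(s)$ and $\sigma\alpha(s)$ satisfy the same multiplicative relations. Therefore
\[
c_Y\le c_m(\Lambda),\qquad c_W\le c_m(\Lambda),\qquad c_U\le c_a(\Lambda).
\]
If $\rk\Lambda=l$, these three codimensions vanish by admissibility, so $\mathbf H=\mathbf G$, which is excluded. If $\rk\Lambda<l$, the two sides of \eqref{eq:admissible} lie in $\frac1n\Z$, so they differ by at least $1/n$. Inserting the values of $S$ and $d$ in \eqref{eq:zero2}, we get
\[
k^{1/(2n)}=k^{1/n-\eta(l+n)}\ll1,
\]
which is false for $k$ large.
\end{proof}

\subsection{Counting degenerate primes}

\begin{theorem}[Uniform linear subgroup theorem]\label{thm:subgroup}
Let $(\alpha,X,\rho)$ be admissible. There exist $c,C>0$ such that, for every integer $k\ge1$ and every $x\ge2$, at most $C\pi(x)\min(k,x)^{-c}$ primes $p\le x$ lie below a $k$-degenerate prime of $E$.
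\end{theorem}

\begin{proof}
First let $k$ and $\lambda$ be as in Notation~\ref{not:parameters}. For $\sigma\in\Gal(E/\Q)$, let $B_\sigma$ be the set of primes $p\in(\lambda,2\lambda]$ which lie below a $k$-degenerate prime with Frobenius $\sigma$. By Proposition~\ref{prop:rank}, the matrix $NA_\sigma$ has a nonzero minor $\Delta\in\cO_E$ of size $L$. Propositions~\ref{prop:frob} and~\ref{prop:size} give
\[
\frac{kL}4\sum_{p\in B_\sigma}\log p\le\log|\mathrm N_{E/\Q}(\Delta)|\ll L\big(\log L+\lambda k^{1-\eta}\log k\big).
\]
As $\log L\ll\log\lambda$, summing over $\sigma$ yields
\begin{equation}\label{eq:dyadic}
\#\bigcup_\sigma B_\sigma\ll k^{-\eta/2}\frac{\lambda}{\log\lambda}.
\end{equation}

For bounded $k$ or bounded $x$, the theorem holds after increasing $C$. Suppose that $k$ is large and that $k\le x^{1/(4\nu)}$. The primes $p\le\sqrt x$ contribute $O(\pi(x)k^{-\eta/2})$. The other primes $p\le x$ are covered by the intervals $(\lambda,2\lambda]$, where $\lambda$ is a power of $2$ with $\sqrt x/2\le\lambda\le x$. These satisfy $\lambda\ge k^\nu$, and the sum of the bounds \eqref{eq:dyadic} is again $O(\pi(x)k^{-\eta/2})$. If $k>x^{1/(4\nu)}$, a $k$-degenerate prime is also $\lfloor x^{1/(4\nu)}\rfloor$-degenerate, and we use the previous case. This proves the theorem with $c=\eta/(8\nu)$.
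\end{proof}

\section{Uniform bounds for regulators}

In this section, we deduce the theorems of the introduction from Theorem~\ref{thm:subgroup}.

\subsection{The uniform rank theorem}

In this subsection, we attach admissible data to a semistable matrix by restriction of scalars.

\begin{theorem}\label{thm:matrix}
Let $M$ be a semistable $n\times e$ matrix with entries in $\cL$, and let $\rho\ge0$ be an integer such that
\begin{equation}\label{eq:rho}
\rho\Big(\frac1n+\frac2e\Big)<1.
\end{equation}
Then $m_{\rho+1}(M,-)$ is tight.
\end{theorem}

\begin{proof}
Note that \eqref{eq:rho} implies $\rho+1\le\min(n,e)$. After multiplying $M$ by a positive integer, we may write $M=\sum_jM_j\otimes\gamma_j$, where $E$ is a Galois number field, the $\gamma_j\in E^\times$ are multiplicatively independent, and the $M_j$ have entries in $\cO_E$. Let $g=[E:\Q]$, and let $\omega_1,\dots,\omega_g$ be a basis of $\cO_E$.

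\emph{The data.} We identify $\cO_E^e$ with $\Z^l$, where $l=eg$. For $s\in\cO_E^e$, write the $i^{th}$ coordinate of $M_js$ as $\sum_\mu m_{ji\mu}(s)\,\omega_\mu$ with $m_{ji\mu}(s)\in\Z$. We set
\[
\alpha_{i\mu}(s):=\prod_j\gamma_j^{m_{ji\mu}(s)},\qquad X(s):=\big(\sigma(s)\big)_{\sigma\in\Gal(E/\Q),\,\sigma\ne1}.
\]
Thus $\alpha$ has $ng$ coordinates and $X$ has $b=l-e$ coordinates.

\emph{Admissibility.} Let $\Lambda\subseteq\cO_E^e$ be a subgroup of rank $l'$, and let $\Lambda_\Q\subseteq E^e$ be its $\Q$-span. Consider the isomorphism
\[
E\otimes_\Q E^e\xrightarrow{\ \cong\ }\bigoplus_{\sigma\in\Gal(E/\Q)}E^e,\qquad a\otimes s\longmapsto(a\,\sigma(s))_\sigma.
\]
The $E$-linear extension of $X$ is the projection which forgets the summand $\sigma=1$. Let $V_1$ be the intersection of $E\otimes\Lambda_\Q$ with this summand, and let $e':=\dim_EV_1$. The span of $X(\Lambda)$ has dimension $l'-e'$, so
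\begin{equation}\label{eq:ca}
c_a(\Lambda)=(l-l')-(e-e').
\end{equation}

The Galois group, acting on the left tensor factor, preserves $E\otimes\Lambda_\Q$ and permutes the summands simply transitively. By Galois descent, the direct sum of the conjugates of $V_1$ is equal to $E\otimes V$, for a $\Q$-subspace $V\subseteq\Lambda_\Q$ of dimension $ge'$. For $a\in E$, the element $1\otimes a$ acts on each summand by a scalar, so it preserves $E\otimes V$. Hence $V$ is an $E$-subspace of $E^e$, of dimension $e'$. In particular,
\begin{equation}\label{eq:l}
l-l'\le g(e-e').
\end{equation}
As the $\gamma_j$ are multiplicatively independent, $c_m(\Lambda)$ is the $\Q$-codimension of $\sum_jM_j\Lambda_\Q$ in $E^n$. This subspace contains $\sum_jM_jV$, whose $E$-dimension is at least $ne'/e$ by semistability. Therefore
\begin{equation}\label{eq:cm}
c_m(\Lambda)\le\frac{gn}e\,(e-e').
\end{equation}

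If $l'=l$, then $e'=e$, and $c_a(\Lambda)=c_m(\Lambda)=0$. If $l'<l$, then $e'<e$ by \eqref{eq:l}. By \eqref{eq:ca}, the inequality \eqref{eq:admissible}, with $ng$ in place of $n$, is equivalent to
\[
e-e'>\frac{\rho}{ng}\big(l-l'+2c_m(\Lambda)\big).
\]
By \eqref{eq:l} and \eqref{eq:cm}, the right hand side is at most $\rho(\frac1n+\frac2e)(e-e')$. So the inequality follows from \eqref{eq:rho}, and $(\alpha,X,\rho)$ is admissible.

\emph{Degeneracy.} Let $p$ be odd, unramified in $E$, and such that the $\gamma_j$ are units above $p$. Suppose that $m_{\rho+1}(M,p)\ge(\rho+1)k$. Then there is a prime $\fp\mid p$ such that all the minors of size $\rho+1$ of
\[
\delta_\fp(M):=\sum_j\delta_\fp(\gamma_j)M_j
\]
have valuation at least $(\rho+1)k$. The $(\rho+1)^{st}$ elementary divisor of this matrix over $\cO_\fp$ has valuation at least $k$. So $\delta_\fp(M)\equiv BB'$ modulo $p^k$, where $B$ and $B'$ are matrices over $\cO_\fp$ of sizes $n\times\rho$ and $\rho\times e$. Let $\xi_1(s),\dots,\xi_\rho(s)$ be the coordinates of $B's$.

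For every $\sigma\in\Gal(E/\Q)$, the definition of $\alpha$ gives
\[
\Big(\sum_\mu\sigma(\omega_\mu)\,\delta_\fp(\alpha_{i\mu}(s))\Big)_{1\le i\le n}=\Big(\sum_j\delta_\fp(\gamma_j)\,\sigma(M_j)\Big)\sigma(s).
\]
For $\sigma\ne1$, the coordinates of the right hand side are $\cO_\fp$-linear combinations of those of $X(s)$. For $\sigma=1$, they are congruent modulo $p^k$ to linear combinations of the $\xi_j(s)$. The matrix $(\sigma(\omega_\mu))_{\sigma,\mu}$ is invertible over $\cO_\fp$, because $p$ is unramified. It follows that $\fp$ is $k$-degenerate, and we conclude by Theorem~\ref{thm:subgroup}.
\end{proof}

\begin{corollary}\label{cor:structural}
Theorem~\ref{thmB} holds.
\end{corollary}

\begin{proof}
The integer $\rho=\lceil ne/(e+2n)\rceil-1$ satisfies \eqref{eq:rho}. So part (2) follows from Lemma~\ref{lem:semistable} and Theorem~\ref{thm:matrix}. For part (1), we apply these two results to an $r\times r$ submatrix of full structural rank, and use Remark~\ref{rem:minors}.
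\end{proof}

\begin{remark}\label{rem:third}
At a fixed prime, the condition of Waldschmidt and Roy is $\rho(\frac1n+\frac1e)<1$. The additional factor $2$ in \eqref{eq:rho} comes from the two copies $Y$ and $W$ of the torus, each of which contributes a power of $d$ to \eqref{eq:zero2}. The second copy is what allows the matrix $A_\sigma$ to be independent of $p$.
\end{remark}

\subsection{The regulator of a number field}

In this subsection, $K$ is a number field. Given $u_1,\dots,u_e\in K^\times$, we denote by $M(u_1,\dots,u_e)$ the matrix $(1\otimes\sigma(u_j))_{\sigma,j}$ over $\cL$, whose rows are indexed by the embeddings $\sigma:K\to\Qb$. We write $M_K$ for this matrix when $u_1,\dots,u_r$ is a system of fundamental units.

\begin{lemma}\label{lem:compare}
For all but finitely many $p$, the quantity $m_\rho(M(u_1,\dots,u_e),p)$ is the sum of the valuations of the first $\rho$ elementary divisors of the map $\Z_p^e\to\cO_K\otimes\Z_p$ defined by $\delta(u_1),\dots,\delta(u_e)$. In particular,
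\[
m_\rho(M_K,p)=a_1(p)+\dots+a_\rho(p).
\]
\end{lemma}

\begin{proof}
For every $\iota$, the embeddings $\iota\circ\sigma$ identify $\cO_K\otimes W(\overline{\mathbb F}_p)$ with $\prod_\sigma W(\overline{\mathbb F}_p)$, and each of the maps $\cO_K\otimes\Z_p\to W(\overline{\mathbb F}_p)$ commutes with $\delta$. After extending scalars, the matrix of the map is therefore $\delta_\iota(M(u_1,\dots,u_e))$.
\end{proof}

\begin{corollary}\label{cor:third}
If $K$ has unit rank $r\ge1$, then $a_{\lceil r/3\rceil}$ is tight.
\end{corollary}

\begin{proof}
The $\Qb$-linear map $\cL\to\C$ given by $\beta\otimes\gamma\mapsto\beta\log|\gamma|$ sends $M_K$ to a matrix of rank $r$, by Dirichlet's unit theorem. So $M_K$ has structural rank $r$, and we apply Theorem~\ref{thmB}\,(1) and Lemma~\ref{lem:compare}.
\end{proof}

\begin{theorem}\label{thm:galois}
With the notation of Theorem~\ref{thmC}, the function $a_{r^\flat}$ is tight. If $d_V^+\le1$ whenever $V^H\ne0$, then $r^\flat=r$.
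\end{theorem}

\begin{proof}
Let $\mathcal U:=\Qb\otimes\cO_{\widetilde K}^\times\subseteq\cL$. By Dirichlet's theorem, $\mathcal U\oplus\Qb$ is the permutation representation of $G$ on the infinite places of $\widetilde K$. So
\[
\mathcal U\cong\bigoplus_{V\ne1}V\otimes N_V,\qquad\dim N_V=d_V^+.
\]
The matrix $M_K$ is the matrix of the bilinear map
\[
\Qb[G/H]\times\mathcal U^H\longrightarrow\mathcal U,\qquad(\sigma,u)\longmapsto\sigma u.
\]
We have $\Qb[G/H]\cong\bigoplus_V\Hom(V^H,V)$ and $\mathcal U^H\cong\bigoplus_{V\ne1}V^H\otimes N_V$. In these terms, the bilinear map is the direct sum over $V\ne1$ of $\dim V^H$ copies of the tautological map $V\times N_V\to V\otimes N_V$, and it vanishes on the summand $V=1$.

Hence $M_K$ is equivalent over $\Qb$, up to zero rows, to a block diagonal matrix with $\dim V^H$ blocks of size $d_V\times d_V^+$ for each $V\ne1$. The entries of each block form a basis of $V\otimes N_V$, so they are linearly independent. We apply Theorem~\ref{thmB}\,(2) to the transpose of each nonempty block. The first claim then follows from Remark~\ref{rem:minors} and Lemma~\ref{lem:compare}. The second follows from the formula $r=\sum_{V\ne1}d_V^+\dim V^H$.
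\end{proof}

For a sufficiently large group of elements of $K^\times$, we obtain a bound on the whole cokernel, for every number field.

\begin{corollary}
Let $n=[K:\Q]$, and let $u_1,\dots,u_e\in K^\times$, with $e>2n(n-1)$, be such that their $ne$ conjugates are multiplicatively independent. Then the length of the $\Z_p$-module
\[
(\cO_K\otimes\Z_p)\big/\textstyle\sum_j\Z_p\,\delta(u_j)
\]
is a tight function of $p$.
\end{corollary}

\begin{proof}
The hypothesis on $e$ means that $\lceil ne/(e+2n)\rceil=n$. We apply Theorem~\ref{thmB}\,(2) and Lemma~\ref{lem:compare}.
\end{proof}

\begin{remark}[Class field theory]
Let $p$ be prime to $2\Delta_K$ and to the class number of $K$. By Remark~\ref{rem:log} and class field theory, the Galois group of the maximal abelian pro-$p$ extension of $K$ unramified outside $p$ is
\[
\Z_p^{\,r_2+1}\times\prod_{i=1}^r\Z_p/p^{a_i(p)}\Z_p,
\]
where $p^\infty:=0$. The $p$-part of the ray class group of modulus $p^{j+1}$ is its reduction modulo $p^j$. By Theorem~\ref{thm:galois}, outside a set of primes of upper density $O(k^{-c})$, this $p$-part has order at most
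\[
p^{([K:\Q]-r^\flat)j+r^\flat k}
\]
for all $j\ge1$ simultaneously.
\end{remark}

{\footnotesize
\begin{thebibliography}{BGKK18}

\bibitem[Bac26]{Bac26} Bachmann, \emph{There are infinitely many non-Wolstenholme and non-Wieferich primes}, arXiv:2612.09531.

\bibitem[BG26]{BG26} T.~Bouis and Q.~Gazda, \emph{The cyclosyntomic regulator of a number field}, arXiv:2602.21894.

\bibitem[BGKK18]{BGKK18} G.~B\"ockle, D.-A.~Guiraud, S.~Kalyanswamy and C.~Khare, \emph{Wieferich primes and a mod $p$ Leopoldt conjecture}, arXiv:1805.00131.

\bibitem[Bru67]{Bru67} A.~Brumer, \emph{On the units of algebraic number fields}, Mathematika \textbf{14} (1967), 121--124.

\bibitem[Dob79]{Dob79} E.~Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. \textbf{34} (1979), 391--401.

\bibitem[Gra16]{Gra16} G.~Gras, \emph{Les $\theta$-r\'egulateurs locaux d'un nombre alg\'ebrique : conjectures $p$-adiques}, Canad. J. Math. \textbf{68} (2016), 571--624.

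\bibitem[Kat91]{Kat91} K.~Kato, \emph{The explicit reciprocity law and the cohomology of Fontaine--Messing}, Bull. Soc. Math. France \textbf{119} (1991), 397--441.

\bibitem[Lau89]{Lau89} M.~Laurent, \emph{Rang $p$-adique d'unit\'es et action de groupes}, J. reine angew. Math. \textbf{399} (1989), 81--108.

\bibitem[Lau91]{Lau91} M.~Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque \textbf{198--200} (1991), 209--230.

\bibitem[LPF26]{LPF26} \emph{The largest prime factor of $a^n-b^n$ exceeds $n^{3/2-\varepsilon}$ for almost all $n$}, arXiv:2612.21348.

\bibitem[MR19]{MR19} C.~Maire and M.~Rougnant, \emph{A note on $p$-rational fields and the $abc$-conjecture}, arXiv:1903.11271.

\bibitem[NW26]{NW26} \emph{More than one third of primes are non-Wieferich}, arXiv:2612.36233.

\bibitem[Phi86]{Phi86} P.~Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France \textbf{114} (1986), 355--383; errata et addenda, \textbf{115} (1987), 397--398.

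\bibitem[Roy92]{Roy92} D.~Roy, \emph{Matrices whose coefficients are linear forms in logarithms}, J. Number Theory \textbf{41} (1992), 22--47.

\bibitem[VPR26]{VPR26} \emph{Varying-prime rigidity for $p$-adic exponentials and abelian formal groups}, arXiv:2612.39936.

\bibitem[Wal81]{Wal81} M.~Waldschmidt, \emph{Transcendance et exponentielles en plusieurs variables}, Invent. Math. \textbf{63} (1981), 97--127.

\bibitem[Wal00]{Wal00} M.~Waldschmidt, \emph{Diophantine approximation on linear algebraic groups}, Grundlehren Math. Wiss. \textbf{326}, Springer, 2000.

\end{thebibliography}
}

\end{document}
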